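# A subexponential bound for the number of binary forms with given invariant order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an order of degree $n$ is the invariant order of at most $\exp(Cn^{1-\gamma})$ classes of integral binary forms, where $C,\gamma>0$ are absolute constants. The same bound holds for the number of monogenizations. The best previous bounds were exponential in $n^2$. Over a ring of $S$-integers, our exponent is linear in $|S|$.

## 1. Introduction

Let $k$ be a number field, $S$ a set of $s<\infty$ places containing the infinite ones, and $\mathcal O_S$ the ring of $S$-integers. Two binary forms over $\mathcal O_S$ are *equivalent* if they differ by a substitution from $\mathrm{GL}_2(\mathcal O_S)$. Let $F=a_0X^n+\dots+a_nY^n\in\mathcal O_S[X,Y]$ be irreducible over $k$, with $F(\theta,1)=0$. Its *invariant order* $\mathcal O_F$ has $\mathcal O_S$-basis
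$$1,\quad a_0\theta,\quad a_0\theta^2+a_1\theta,\quad\dots,\quad a_0\theta^{n-1}+\dots+a_{n-2}\theta .$$
Put $\mathfrak h=1$ for odd $n$. For even $n$, let $\mathfrak h$ be the order of the $2$-torsion subgroup of the class group of $\mathcal O_S$.

**Known results.** By work of Birch and Merriman [BM], only finitely many classes of forms have a given invariant order.

- Bérczes, Evertse and Győry [BEG, Theorem 2.1] bounded their number by $2^{24n^3s}\mathfrak h$. They also showed that the factor $\mathfrak h$ is needed.
- Evertse and Győry [EG, Chapter 17] made the exponent quadratic in $n$. Over $\mathbb Z$ their bound is $2^{5n^2}$. To my knowledge this is the best bound for general $n$; see also [E3, §1].
- For the number of monogenizations of an order, Evertse [E2] obtained $2^{4(n+5)(n-2)}$.
- Over $\mathbb Z$, the number of classes of forms is $1$ for $n=3$ (Delone and Faddeev) and at most $10$ for $n=4$ (Bhargava [Bh]).

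**New results.** We replace the exponent $n^2$ by a power of $n$ smaller than the first.

**Theorem 1.** *There are absolute constants $C,\gamma>0$ with the following property. For every $k$, every $S$, and every $\mathcal O_S$-order $\mathcal O$ in an extension of $k$ of degree $n\ge3$, the irreducible forms $F\in\mathcal O_S[X,Y]$ with $\mathcal O_F\cong\mathcal O$ lie in at most*
$$\mathfrak h\cdot\exp\big(Cs\,n^{1-\gamma}\big)$$
*equivalence classes.*

**Corollary 2.** *After enlarging $C$, the following hold.*

1. *If $\mathcal O$ is an order in a number field of degree $n\geq 3$, the $\alpha$ with $\mathbb Z[\alpha]=\mathcal O$ lie in at most $\exp(Cn^{1-\gamma})$ classes $\pm\alpha+\mathbb Z$.*
2. *In the bound of [BEG, Theorem 2.2] for forms of given discriminant, the factor $2^{24n^3(s+\omega_S(\mathfrak c))}$ can be replaced by $\exp(C(s+\omega_S(\mathfrak c))n^{1-\gamma})$.*

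Even a bound $\mathfrak h\, C^{ns}$ appears to be new. The constants are effective, but I have not computed them, and $\gamma$ is very small. The improvement therefore concerns large $n$, uniformly in $k$, $S$ and $\mathcal O$.

Both results follow from a theorem on cross ratios. Let $[K:k]=n\ge4$, let $L$ be the normal closure of $K/k$, and let $G=\mathrm{Gal}(L/k)$. Write $\theta_1,\dots,\theta_n$ for the conjugates of $\theta\in K$, so that $G$ acts transitively on $[n]=\{1,\dots,n\}$. For a generator $\theta$ of $K/k$ and a quadruple $\tau=(a,b,c,d)$ of distinct indices, put
$$\mathrm{cr}_\tau\theta=\frac{(\theta_a-\theta_b)(\theta_c-\theta_d)}{(\theta_a-\theta_c)(\theta_b-\theta_d)} .$$

**Theorem 3.** *Let $\mathcal X$ be a set of pairwise $\mathrm{PGL}_2(k)$-inequivalent generators of $K/k$. Suppose that $\mathrm{cr}_\tau\theta/\mathrm{cr}_\tau\theta'$ is a unit at all places not above $S$, for all $\tau$ and all $\theta,\theta'\in\mathcal X$. Then $|\mathcal X|\le\exp(Csn^{1-\gamma})$.*

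*Deduction of Theorem 1 and Corollary 2.* Consider the pairs $(F,\theta)$ whose invariant order equals $\mathcal O$. By [BEG, Lemma 5.1], the ideal generated by $\mathrm{cr}_\tau\theta$ over the integral closure of $\mathcal O_S$ in $L$ depends only on $\mathcal O$ and $\tau$. So Theorem 3 bounds the number of $\mathrm{PGL}_2(k)$-classes of $\theta$. For $n=3$ there is only one such class. By [BEG, Proposition 5.3], each class gives at most $n^s\mathfrak h$ classes of pairs under $\mathrm{GL}_2(\mathcal O_S)$. This proves Theorem 1.

Part 2 of the corollary follows by using Theorem 1 in [BEG, §7]. For part 1, let $F_\alpha$ be the monic form with root $\alpha$. If $U\in\mathrm{GL}_2(\mathbb Z)$ transforms $(F_\alpha,\alpha)$ into $(F_\beta,\beta)$, then the first column of $U$ solves $F_\alpha=1$ and determines $\pm\beta+\mathbb Z$. This Thue equation has $O(n)$ solutions [BoS]. ∎

**Method.** By a gap principle, $\theta$ is essentially determined by the approximate distances between its conjugates. Elements whose conjugates cluster strongly are counted in §5 by a determinant argument in the style of [BP].

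For two of the remaining elements $\theta,\theta'$, we show in §6 that the points $(\theta_i,\theta'_i)$ are equidistributed, either in a product or on a curve of small degree. This is in the spirit of the equidistribution of small points [Y], but we prove it directly. In both cases, certain intersection numbers of subsets of $[n]$ are confined to short lists. The polynomial method for restricted intersections, as in [FW], then finishes the proof in §7.

## 2. Conventions and quoted results

All implied constants are absolute. We write $h$ for the absolute logarithmic height, $\operatorname{avg}$ for an average, and $\|\cdot\|$ for the largest absolute value of a coordinate or coefficient.

For bounded $n$, each cross ratio takes $\exp(O(s))$ values on $\mathcal X$, by the bound of [BS] for unit equations. The cross ratios determine the $\mathrm{PGL}_2(k)$-class, so Theorem 3 follows in that case. **From now on $n$ exceeds a large absolute constant.**

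Besides textbook facts, we use three results.

**(R)** (Roth's lemma, in the form of [E1, Theorem 3].) There is a constant $C_1$ with the following property. Let $r\ge2$, and let $0\ne P\in\mathbb Z[X_1,\dots,X_r]$ have degree at most $d_a$ in $X_a$. Let $x_1,\dots,x_r$ be algebraic numbers. Suppose that, for all $a$,
$$d_a/d_{a+1}\ge r^{C_1},\qquad d_ah(x_a)\ge r^{C_1r}(d_1+\dots+d_r+\log\|P\|).$$
Then some derivative of $P$ of order $(i_1,\dots,i_r)$ with $\sum i_a/d_a<1$ is nonzero at $(x_1,\dots,x_r)$.

**(Z)** ([BZ, Corollary 2.4]; see also [BS, §2].) Put $D(x,x')=h(x'/x)+h\big((1-x')/(1-x)\big)$. If $x,x',x''$ are distinct algebraic numbers other than $0,1$, then $D(x,x')+D(x,x'')\gg1$.

**(W)** ([W], [PR].) Any $T\ge2$ real polynomials of degree at most $4$ in $D$ variables have at most $T^{O(D)}$ sign patterns.

For a place $v$ of $k$ put $w_v=[k_v:\mathbb Q_v]/[k:\mathbb Q]$. If $v$ is infinite, put $\chi_v=1$ and $\Omega_v=\mathbb C$. Otherwise put $\chi_v=0$, and let $\Omega_v$ be an algebraically closed valued extension of $k_v$ with value group $\mathbb R_{>0}$. The absolute value $|\cdot|=|\cdot|_v$ extends a standard one on $\mathbb Q$. Fix embeddings $L\subset\Omega_v$ over $k$. Then $\sum_vw_v\chi_v=1$, and the product formula reads
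$$\sum_vw_v\operatorname{avg}_{g\in G}\log|g\xi|_v=0\qquad(\xi\in L^*).$$

## 3. Heights and the gap principle

Put $h_v(\theta)=\operatorname{avg}_\tau\big|\log|\mathrm{cr}_\tau\theta|_v\big|$ and $\bar h(\theta)=\operatorname{avg}_\tau h(\mathrm{cr}_\tau\theta)=\frac12\sum_vw_vh_v(\theta)$.

**Lemma 4.** *For each $\theta\in\mathcal X$ and each $v$, some Möbius transformation over $\Omega_v$ takes $\theta_1,\dots,\theta_n$ to points $x_1,\dots,x_n$ with $|x_i|\le2^{-\chi_v}$, such that the numbers $\lambda_{ij}=-\log|x_i-x_j|\ge0$ satisfy*
$$E_v(\theta):=\operatorname{avg}_{i\ne j}\lambda_{ij}\ll h_v(\theta)+\chi_v\log n .$$
*For $v\notin S$ the $\lambda_{ij}$ can be taken independent of $\theta$.*

*Proof.* Send $\theta_a,\theta_b,\theta_c$ to $0,1,\infty$, and let $z_i$ be the image of $\theta_i$. Put
$$\delta_{ij}=\frac{|z_i-z_j|}{\max(1,|z_i|)\max(1,|z_j|)},$$
with the usual meaning at $\infty$. For distinct $i,j\notin\{a,b,c\}$, the numbers $z_i$, $1-z_i$ and $1-z_j/z_i$ are cross ratios. Hence every $\log\delta_{ij}$ is determined by the numbers $\log|\mathrm{cr}_\tau\theta|$ with $\tau$ inside $\{a,b,c,i,j\}$, and is bounded by a constant times the sum of their absolute values. By averaging, some triple $(a,b,c)$ has $\operatorname{avg}|\log\delta_{ij}|\ll h_v(\theta)$. For $v\notin S$ use the same triple for all $\theta$.

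If $v$ is finite, choose $|\zeta|\le1$ with $|z_i-\zeta|\ge1$ for all $i$, and put $x_i=1/(z_i-\zeta)$. Then $|x_i-x_j|=\delta_{ij}$.

If $v$ is infinite, comparing areas gives $|\zeta|\le1$ with $|z_i-\zeta|\ge1/n$ for all $i$. Put $x_i=1/(2n(z_i-\zeta))$. Then $|x_i-x_j|\ge\delta_{ij}/(8n)$. ∎

We fix these *local coordinates* $x_i$ and suppress $v$ from the notation. Put $H(\theta)=\log n+\sum_vw_vE_v(\theta)$. Since $h_v\le4E_v$, we have $H(\theta)\asymp\log n+\bar h(\theta)$.

We shall use nonzero determinants $\mathcal D$ built from the conjugates of several elements of $\mathcal X$. They depend on a random choice of indices whose law is $G$-invariant. Say that $\mathcal D$ has *weight $\omega$ in $\theta$* if applying a Möbius transformation $g=(g_{ab})$ to all the $\theta_i$ multiplies $\mathcal D$ by
$$(\det g)^\omega\prod_i(g_{21}\theta_i+g_{22})^{-e_i},\qquad\text{where }\mathbb Ee_i=2\omega/n\text{ for all }i.$$
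Such a substitution leaves $\mathbb E\log|\mathcal D|-\omega\operatorname{avg}_{i\ne j}\log|\theta_i-\theta_j|$ unchanged. Let $\mathcal D_v$ be the determinant in the local coordinates at $v$, and let $\omega_\theta$ be its weights. The product formula then gives
$$\sum_vw_v\,\mathbb E\log|\mathcal D_v|=-\sum_\theta\omega_\theta\sum_vw_vE_v(\theta).\tag{1}$$

**Lemma 5.** *The numbers $H(\theta)$, $\theta\in\mathcal X$, lie in $(ns)^{O(1)}$ intervals $[H,2H)$.*

*Proof.* We use Roth's method, without sorting the solutions into approximation classes. The number $H(\theta)$ is within a factor $n^{O(1)}$ of $1+\max_\tau h(\mathrm{cr}_\tau\theta)$. So it suffices to fix $\tau$ and prove the assertion for the numbers $1+h(x)$, where $x=\mathrm{cr}_\tau\theta$.

These $x$ lie in one extension of $k$ of degree at most $n^4$. Let $S'$ be the set of its $\sigma\le n^4s$ places above $S$. Normalize its absolute values so that $h=\sum_w\log^+|\cdot|_w$. Put $r=200\sigma^3$, let $x_0$ be a value of least height, and let $C_2$ be a large constant. Discard the $x$ with $h(x)\le r^{C_2r}(1+h(x_0))$. They account for $O(r\log r)$ intervals.

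For a remaining $x$ and $w\in S'$, let $b_w(x)h(x)$ be the largest of the three numbers $\log^+|1/z|_w$, $z\in\{x,1-x,1/x\}$. Outside $S'$ these three numbers are the same as for $x_0$. At each place at most one of the three $z$ is small. Therefore $\sum_{w\in S'}b_w(x)h(x)=3h(x)+O(1+h(x_0))$, and
$$0\le b_w(x)\le2,\qquad 2.9\le\sum_{w\in S'}b_w(x)\le4 .$$

Suppose there are remaining $x_1,\dots,x_r$ whose heights satisfy $h_{a+1}\ge r^{C_2}h_a$. Put $d_a=\lfloor B/h_a\rfloor$, where $B\to\infty$. For each $w$, let $(U_a,V_a)$ be $(X_a,Y_a)$, $(Y_a-X_a,Y_a)$ or $(Y_a,X_a)$, according to the $z$ that defines $b_w(x_a)$. We seek a nonzero integral polynomial $P$, homogeneous of degree $d_a$ in $(X_a,Y_a)$, that for each $w\in S'$ involves only monomials $\prod U_a^{j_a}V_a^{d_a-j_a}$ with
$$\sum_ab_w(x_a)\Big(\frac{j_a}{d_a}-\frac12\Big)\ge-\frac r{10\sigma}.\tag{2}$$
By Hoeffding's inequality, the proportion of tuples $j$ violating (2) is at most $\exp(-r/(200\sigma^2))\le1/(2\sigma)$. So Siegel's lemma provides $P$ with $\log\|P\|\ll\sum d_a$.

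By (R), a divided derivative of $P$ of order $(i_a)$, with $\sum i_a/d_a<1$, is nonzero at the point $((x_a,1))_a$. The product formula for this value gives
$$0\le\sum_ad_ah_a+O\Big(\sum_ad_a\Big)-\sum_{w\in S'}\ \min_{j\text{ satisfying (2)}}\ \sum_ab_w(x_a)h_a(j_a-i_a).$$
Dividing by $B$ and letting $B\to\infty$ gives $0\le r+O(r/h_1)-(1.45r-0.1r)+4$, which is false. Hence the remaining heights lie in fewer than $r$ intervals of ratio $r^{C_2}$. ∎

Fix one interval $[H,2H)$. For $v\in S$, let $H_v$ be the least positive multiple of $H/(sw_v)$ that is at least $E_v(\theta)+\chi_v\log n$. For $v\notin S$, let $H_v=E_v(\theta)$, which does not depend on $\theta$. Then
$$E_v(\theta)+\chi_v\log n\le H_v,\qquad 0\le\lambda_{ij}\le n^2H_v,\qquad\sum_vw_vH_v\le3H.\tag{3}$$
There are at most $\binom{3s}s\le8^s$ possible tuples $(H_v)$. So, at the cost of a factor $\exp(O(s\log n))$, **we assume that $H$ and all the $H_v$ are the same for all $\theta\in\mathcal X$.**

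Define
$$\partial(\theta,\theta')=\operatorname{avg}_\tau D(\mathrm{cr}_\tau\theta,\mathrm{cr}_\tau\theta')=\sum_{v\in S}w_v\operatorname{avg}_\tau\Big|\log\Big|\frac{\mathrm{cr}_\tau\theta}{\mathrm{cr}_\tau\theta'}\Big|_v\Big| .$$

**Lemma 6.** *For each $\theta\in\mathcal X$, at most one other $\theta'\in\mathcal X$ has $\partial(\theta,\theta')\le H/(\log n)^2$.*

*Proof.* Let $\theta'\ne\theta$. An *agreement set* is a set $\{i:g\theta_i=\theta_i'\}$ with at least three elements, where $g\in\mathrm{PGL}_2(L)$. Distinct agreement sets share at most two elements, and $G$ permutes them. None equals $[n]$, since then $g$ would be defined over $k$.

Suppose an agreement set has more than $0.3n$ elements. Then it has two or three conjugates, and they cover $[n]$. Each has at most $n/2+1$ elements, and every other agreement set has at most six.

Call $\tau$ *tied* if $\mathrm{cr}_\tau\theta=\mathrm{cr}_\tau\theta'$, that is, if $\tau$ lies in an agreement set. In the situation just described, the proportion of tied quadruples is at most $3/16+O(1/n)$. Otherwise it is at most $0.3$, since three indices determine $g$.

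If $\tau$ is not tied, put $x=\mathrm{cr}_\tau\theta$, $x'=\mathrm{cr}_\tau\theta'$, $u=x'/x$ and $u'=(1-x')/(1-x)$. Then $x=(1-u')/(u-u')$, so $h(x)\ll1+D(x,x')$.

If $(a,b,c,d)$ is tied, use $\mathrm{cr}_{abcd}=\mathrm{cr}_{abed}\,\mathrm{cr}_{aecd}$ and average over the at least $n/3$ indices $e$ outside its agreement set. The two quadruples on the right are not tied, and each quadruple is used at most $2n$ times in all. It follows that $\bar h(\theta)\ll1+\partial(\theta,\theta')$.

For a third element $\theta''$, the three cross ratios are distinct for at least a tenth of all $\tau$. So (Z) gives $\partial(\theta,\theta')+\partial(\theta,\theta'')\gg1$. Altogether, this sum is $\gg1+\bar h(\theta)\gg H/\log n$. ∎

## 4. Patterns and discs

**Lemma 7.** *Consider $T\ge2$ conditions on $u\in\Omega_v^D$ of the form $|P(u)/P'(u)|\le c$. Here $c>0$, and $P,P'$ are products of at most two affine-linear forms. As $u$ runs over the points where no $P'$ vanishes, the set of satisfied conditions takes at most $(DT)^{O(D)}$ values.*

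*Proof.* For infinite $v$ this is (W). For finite $v$ the conditions are locally constant, so we may assume that none of the nonzero forms vanishes at $u$. Among the forms, choose a basis $(\ell_j)$ of their span that maximizes $|\det(\ell_j)|/\prod|\ell_j(u)|$. There are $T^{O(D)}$ possible bases.

If $\ell=\sum c_j\ell_j$ is one of the forms, maximality gives $|c_j\ell_j(u)|\le|\ell(u)|$. Hence $|\ell(u)|=\max_j|c_j\ell_j(u)|$. Given the basis, the conditions are therefore decided by the signs of $(DT)^{O(1)}$ affine functions of the at most $D+1$ real numbers $\log|\ell_j(u)|$. Apply (W). ∎

Fix $\theta$ and $v\in S$. A finite system of closed discs $|x-z|\le\rho$ partitions $[n]$ into *atoms*: two indices lie in the same atom if their points $x_i$ lie in the same discs. An index $i$ is *$\eta$-marginal* if $\big|\log(|x_i-z|/\rho)\big|\le\eta H_v$ for some disc of the system.

**Lemma 8.** *There is an absolute integer $\kappa\ge3$ with the following property. For $n^{-1/2}\le\varepsilon\le1/10$ there is a system of at most $\varepsilon^{-\kappa}$ discs, with at most $\varepsilon^{-\kappa}$ atoms, such that:*

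- *(a) For each $\xi\in\Omega_v$ there are $O(\varepsilon n)$ exceptional indices, including any $i$ with $x_i=\xi$, outside which $\log|x_i-\xi|$ varies by $O(\varepsilon H_v)$ on each atom.*
- *(b) For every $\eta>0$, at most $\varepsilon^{-\kappa}\eta n$ indices are $\eta$-marginal.*
- *(c) Each disc has $|z|\le n^{\chi_v}$ and $|\log\rho|\le\varepsilon^{-3}H_v$.*

*Proof.* If $|\xi|>n^{\chi_v}$, then $\log|x_i-\xi|$ varies by $O(\chi_v/n)$, and (a) is automatic.

Let $|\xi|\le n^{\chi_v}$. Then $\log|x_i-\xi|\le2H_v$. Any two indices with $\log|x_i-\xi|\le-\varepsilon^{-2}H_v$ have $\lambda_{ij}\ge\varepsilon^{-2}H_v/2$. By (3), there are $O(\varepsilon n)$ such indices. Let $\phi_\xi(i)$ record the position of $\log|x_i-\xi|$ among the multiples of $\varepsilon H_v$ in the interval $\mathcal I=[-2\varepsilon^{-2}H_v,3H_v]$.

Let $\Xi$ be a maximal set of such $\xi$ whose functions $\phi_\xi$ differ pairwise at more than $\varepsilon n$ indices. We bound $|\Xi|$ by Dudley's argument [D]. With positive probability, a random sample of $\lceil2\varepsilon^{-1}\log|\Xi|\rceil$ indices distinguishes all these functions. Lemma 7 with $D=1$ then gives $|\Xi|\le(\varepsilon^{-1}\log(2|\Xi|))^{O(1)}$. Hence $|\Xi|\le\varepsilon^{-O(1)}$.

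Take all discs with centre in $\Xi$ and $\log\rho\in(\beta+\varepsilon H_v\mathbb Z)\cap\mathcal I$, where $\beta$ is a shift to be chosen. Then (c) is clear, (a) follows from the maximality of $\Xi$, and Lemma 7 bounds the number of atoms.

For (b), consider the counting measure of the finite numbers $\log|x_i-z|$, for $i\in[n]$ and $z\in\Xi$, on the circle $\mathbb R/\varepsilon H_v\mathbb Z$. By the weak-type maximal inequality, its maximal function is $O(|\Xi|n/(\varepsilon H_v))$ at some point $\beta$. This choice gives (b). ∎

**Parameters.** Put
$$Q=\lfloor n^{1/(72000\kappa^2)}\rfloor,\quad\varepsilon=Q^{-4},\quad J=\varepsilon^{-\kappa},\quad m=J^{15},\quad J'=m^{12\kappa}\le n^{1/100}.$$
For each $\theta$ and each $v\in S$ we fix two systems of discs.

- The *coarse system* is given by Lemma 8 with parameter $\varepsilon$. We repeat discs so that there are exactly $J$.
- The *fine system* is the union of the coarse system and the system given by Lemma 8 with parameter $m^{-11}$. It has at most $J'$ discs, at most $J'$ atoms, and at most $J'\eta n$ indices that are $\eta$-marginal.

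## 5. Clustered elements

Let $q=\lceil n^{3/4}\rceil$. For each place $v$, let $\mathcal N_v(i)$ consist of $q$ indices $j\ne i$ with the largest $\lambda_{ij}$. Put
$$\Lambda_{v,i}=\operatorname{avg}_{j\in\mathcal N_v(i)}\lambda_{ij},\qquad\Lambda_v(\theta)=\operatorname{avg}_i\Lambda_{v,i}.$$
Call $\theta$ *clustered* if $\sum_vw_v\Lambda_v(\theta)>QH$, the sum being over all places.

**Proposition 9.** *There are at most $\exp(O(snQ^{-1/3}\log n))$ clustered elements.*

*Proof.* Put $\delta=Q^{-1/3}$. By averaging, for each $\theta$ and each $v\in S$ there is a set $Y_v$ of $\lceil\delta n\rceil$ indices with
$$\sum_{i\in Y_v}\ \sum_{j\in Y_v\cap\mathcal N_v(i)}\lambda_{ij}\ge\tfrac12\delta^2nq\Lambda_v(\theta).\tag{4}$$
For $v\notin S$ put $Y_v=[n]$.

By Lemma 7 and (3), the clustered elements fall into $\exp(O(s\delta n\log n))$ groups with the following property. Within a group the sets $Y_v$ are the same, and each $\lambda_{ij}$ with $i,j\in Y_v$ varies by at most $H_v$. Fix a group. Let $M=2^r$ satisfy $n/(2q)<M\le n/q$.

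**Claim.** *For any $\theta^{(1)},\dots,\theta^{(r)}$ in the group, the $M$ products $\prod_{a\in A}\theta^{(a)}$, $A\subset[r]$, are linearly dependent over $k$.*

Suppose not. Then the $n\times M$ matrix of their conjugates has rank $M$. Draw independent uniform indices $i_1,\dots,i_{M/8}$. Call a position $l$ *free* if row $i_l$ is not in the span of the rows drawn at the other positions. The rows at free positions are independent. Extend them uniformly at random to a basis of rows, and let $\mathcal D$ be its determinant.

The law of this basis is $G$-invariant, and $\mathcal D$ has weight $M/2$ in each $\theta^{(a)}$. By (1),
$$\sum_vw_v\,\mathbb E\log|\mathcal D_v|\ge-rMH.\tag{5}$$

Condition on $i_l=i$ and $i_{l'}=j$, where $i\ne j$. We show that $l$ is free with probability at least $3/4$. Consider the shorter rows formed from $\theta^{(1)},\dots,\theta^{(r-1)}$, which have rank $M/2$. Let $W$ be the span of the short rows drawn at positions other than $l,l'$. By transitivity, the probability that short row $i$ lies in $W$ does not depend on $i$. At most $M/8$ members of a fixed basis of short rows lie in $W$, so this probability is at most $1/4$.

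If short row $i$ is not in $W$, some multilinear polynomial in $r-1$ variables vanishes at the other drawn indices but not at $i$. After multiplication by $X_r-\theta_j^{(r)}$ it also vanishes at $j$, and still not at $i$. So $l$ is free.

Now fix $v$, and let $\lambda_{ij}$, $\mathcal N_v$ and $\Lambda_v$ refer to $\theta^{(1)}$. Call a pair of positions $l'<l$ *useful* if:

- both positions are free;
- $i_l\in Y_v$ and $i_{l'}\in Y_v\cap\mathcal N_v(i_l)$;
- no third position has its index in $\mathcal N_v(i_l)$.

Given values of $i_l,i_{l'}$ that satisfy the second condition, the pair is useful with probability at least $1-\frac14-\frac14-\frac18$.

For each useful pair, subtract the original row $i_{l'}$ from row $i_l$ in $\mathcal D_v$. This operation is unitriangular and changes each row at most once. The changed row has entries of size at most $r^{\chi_v}\exp(H_v-\lambda_{i_li_{l'}})$. Unchanged rows have entries of size at most $1$. By (4), for some absolute $c>0$,
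$$\mathbb E\log|\mathcal D_v|\le O(MH_v)-cM\delta^2\Lambda_v .$$
Summing over $v$ and comparing with (5) gives $Q^{1/3}=\delta^2Q\ll r\ll\log n$. This is false, and the claim follows.

Take a longest sequence in the group whose products are linearly independent, and let $V\subset K$ be the span of those products. By the claim, $\dim V<M$. By maximality, every $\theta$ in the group equals $\alpha/\beta$ for some nonzero $\alpha,\beta\in V$.

In a cross ratio we may replace each $\theta_i-\theta_j$ by $\alpha_i\beta_j-\alpha_j\beta_i$. This is a fixed linear form in $\alpha\otimes\beta$, which has at most $M^2\le\sqrt n$ coordinates. By Lemma 7, the group splits into $\exp(O(s\sqrt n\log n))$ parts on which every $\log|\mathrm{cr}_\tau\theta|_v$, $v\in S$, varies by at most $H_v/n$. Within a part $\partial\le3H/n$. By Lemma 6, each part has at most two elements. ∎

## 6. Intersection numbers of two unclustered elements

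A *coarse set* of $\theta$ at $v\in S$ is the set of indices $i$ for which $x_i$ lies in a given coarse disc.

**Proposition 10.** *Let $\theta,\theta'$ be unclustered. There is $S_0\subset S$ with $\sum_{v\in S\setminus S_0}w_vH_v\ll H/Q$ such that one of the following holds for all $v\in S_0$ and all coarse sets $A'$ of $\theta'$ at $v$.*

*(I) For every coarse atom $B$ of $\theta$,*
$$|B\cap A'|=|B||A'|/n+O(nJ^{-4}).$$

*(II) There are integers $1\le d<m$ and $0\le j_B\le d$ such that, with $B$ running over the fine atoms of $\theta$,*
$$\sum_B\Big||B\cap A'|-\frac{j_B}d|B|\Big|\ll nm^{-4}.$$

*Proof.* Write $x_i,\lambda_{ij}$ for the local data of $\theta$, and $y_i,\lambda'_{ij}$ for those of $\theta'$.

**Step 1: a random nonsingular matrix.** There are two cases.

*Case I: no nonzero polynomial over $k$ of degree less than $m$ in each variable vanishes at $(\theta,\theta')$.* Put $N=d=m$.

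*Case II: some such polynomial $R(x,y)$ vanishes there.* Take $R$ irreducible over $k$. Put $d=\deg_yR\ge1$ and $N=\lfloor n^{1/5}\rfloor$.

In both cases, the $M=Nd$ elements $\theta^a\theta'^b$ with $0\le a<N$ and $0\le b<d$ are linearly independent over $k$. Indeed, in Case II a relation would be coprime to $R$. Eliminating $y$ would give a nonzero polynomial of degree at most $Nm+m^2<n$ vanishing at $\theta$.

Choose $M$ indices at which the conjugates of these elements form a nonsingular matrix. Let $I$ be a uniformly random $G$-translate of this set. Given $I$, let $Z,Z'$ be independent uniform $N$-subsets of $[n]\setminus I$. By transitivity, $\mathbb P(i\in I)=M/n$ and $\mathbb P(i\in Z)=N/n$ for all $i$. Define an $M\times M$ matrix with rows indexed by $i\in I$:
$$T=\Big(\frac1{(x_i-x_a)(y_i-y_b)}\Big)_{a\in Z,\,b\in Z'}\ \text{in Case I},\qquad T=\Big(\frac{y_i^{\,b}}{x_i-x_a}\Big)_{a\in Z,\,0\le b<d}\ \text{in Case II}.$$
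Clearing denominators in each row turns the columns into the values of a basis of the polynomials of degree less than $N$ in $x$ and less than $d$ in $y$. Hence $\det T\ne0$. Its weight in $\theta$ is $-M$. Its weight in $\theta'$ is $-M$ in Case I and $M(d-1)/2$ in Case II.

Put $\mu_i=\max_{a\in Z}\lambda_{ia}$, and in Case I add $\max_{b\in Z'}\lambda'_{ib}$ to it. The entries of row $i$ have size at most $e^{\mu_i}$. So at every place,
$$\Delta_v:=MH_v+\sum_{i\in I}\mu_i-\log|\det T|\ge0 .$$

We have $\max_{a\in Z}\lambda_{ia}\le\Lambda_{v,i}+\sum_{a\in Z\cap\mathcal N_v(i)}\lambda_{ia}$, and $N/(n-M)\le1/q$. So, given $I$, this maximum has expectation at most $2\Lambda_{v,i}$. The same argument applies to $\theta'$. As both elements are unclustered, (1) and (3) give
$$\sum_vw_v\,\mathbb E\Delta_v\ll MQH\ \text{ in Case I},\qquad\sum_vw_v\,\mathbb E\Delta_v\ll MmH\ \text{ in Case II}.$$
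Let $S_0$ consist of the $v\in S$ with $\mathbb E\Delta_v\le Q^2MH_v$ in Case I, or with $\mathbb E\Delta_v\le m^2MH_v$ in Case II. Then $\sum_{v\in S\setminus S_0}w_vH_v\ll H/Q$. Fix $v\in S_0$.

**Step 2: $T$ is not small on a large subspace.** Let $W\subset\Omega_v^M$ be a subspace and let $\beta>0$. Then
$$|(Tp)_i|\le e^{\mu_i-\beta}\|p\|\ \text{ for all }p\in W,\ i\in I\quad\Longrightarrow\quad\dim W\le\Delta_v/\beta.\tag{6}$$
To see this, use a minor of maximal size to choose a basis of $W$ with entries of size at most $1$ that contains an identity block. Complete it by standard basis vectors to a matrix $P$ of determinant $\pm1$. Expanding $\det(TP)$ gives $\log|\det T|\le MH_v+\sum\mu_i-\beta\dim W$.

**Step 3: localization in $x$.** In both cases we can write
$$(Tp)_i=\sum_{a\in Z}\frac{p_a(y_i)}{x_i-x_a},$$
where each $p_a$ ranges over the same $d$-dimensional space of functions of $y$. Let $t\geq1$ be an integer and let $\eta>0$. Let $B$ be an atom of a system of at most $J_*$ discs, and let $B^\circ$ be the set of its indices that are not $\eta$-marginal. Suppose $p_a=0$ for $a\notin B^\circ$. We claim that at most $J_*td$ linear conditions on $p$ ensure
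$$|(Tp)_i|\le e^{\mu_i-(t\eta-1)H_v}\|p\|\qquad(i\in I\setminus B).\tag{7}$$

For each disc choose $\varrho\in\Omega_v$ with $|\varrho|=\rho$. Let $u(x)$ be $(x-z)/\varrho$ or its reciprocal, chosen so that $|u(x_a)|\le e^{-\eta H_v}$ for $a\in B^\circ$. Every $i\notin B$ has $|u(x_i)|\ge1$ for one of these functions. For such $i$, summing a geometric series gives
$$\frac1{x_i-x_a}=\Big(\frac{u(x_a)}{u(x_i)}\Big)^t\frac1{x_i-x_a}+\sum_{l=1}^t\varphi_l(x_i)\psi_l(x_a),$$
where the functions $\varphi_l,\psi_l$ depend only on $u$. The $td$ conditions $\sum_a\psi_l(x_a)p_a=0$ remove the contribution of the last sum. This proves (7).

**Step 4: Case I.** Take $\eta=J^{-5}$ and $t=J^{10}$. Let $B$ be a coarse atom of $\theta$. Let $A$ be $A'$ or its complement, and obtain $A^\circ$ from $A$ by removing the indices that are $\eta$-marginal for the coarse system of $\theta'$.

Consider vectors $p$ supported on $(Z\cap B^\circ)\times(Z'\cap A^\circ)$. Apply Step 3 in $x$, and symmetrically in $y$ with the single disc defining $A'$. Also impose $(Tp)_i=0$ for $i\in I\cap B\cap A$. By (6),
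$$|Z\cap B^\circ|\,|Z'\cap A^\circ|\le|I\cap B\cap A|+(J+1)tm+\frac{\Delta_v}{(t\eta-1)H_v}.$$
The left side has expectation at least $M(|B^\circ||A^\circ|/n^2-2M/n)$. Taking expectations and using Lemma 8(b), we get
$$|B||A|/n\le|B\cap A|+O(nJ^{-4}).$$
The two choices of $A$ together give (I).

**Step 5: Case II, localization in $y$.** Take $\eta=n^{-1/15}$ and $t=\lfloor n^{2/15}\rfloor$. Rewrite $R$ in the local coordinates. It has degree less than $m$ in $x$, and $R(x_i,y_i)=0$ for all $i$. Each $R(x_a,\cdot)$ is nonzero. Viewed as a binary form of degree $d$, it has $d$ roots in $\mathbb P^1(\Omega_v)$, counted with multiplicity.

Let $U$ be a disc $|y-z|\le\rho$ or its complement in $\mathbb P^1$, where $|z|\le n^{\chi_v}$ and $|\log\rho|\le2JH_v$. Accordingly put $(g_1,g_2)=(y-z,\varrho)$ or $(\varrho,y-z)$, where $|\varrho|=\rho$. Then $u=g_1/g_2$ satisfies $|u|\le1$ on $U$. Let $U^+=\{|u|\le e^{\eta H_v}\}$, and let $f_U(a)$ be the number of roots of $R(x_a,\cdot)$ in $U$. We prove that, for each fine atom $B$ of $\theta$,
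$$\frac1d\sum_{a\in B}f_U(a)\le\#\{i\in B:y_i\in U^+\}+O(J'n^{14/15}).\tag{8}$$

For $a\in Z\cap B^\circ$ write $R(x_a,y)=g_2^dR_1(u)R_2(u)$. Here $R_1$ is monic of degree $f_U(a)$, and its zeros correspond to the roots in $U$. Restrict $p_a$ to the $f_U(a)$-dimensional space of polynomials
$$p_a=g_2^{d-1}R_2(u)\phi(u),\qquad\deg\phi<f_U(a).$$
Put $p_a=0$ for all other $a$. Let $\tilde\phi$ be the remainder of $u^t\phi$ modulo $R_1$, and put $\tilde p_a=g_2^{d-1}R_2(u)\tilde\phi(u)$. Then
$$g_1^tp_a=g_2^t\tilde p_a+R(x_a,y)s_a(y),\tag{9}$$
where $s_a$ is a polynomial of degree less than $t$ that depends linearly on $p_a$.

We have $\|\tilde p_a\|\le\exp(O(mJH_v))\|p_a\|$, by three estimates:

- Passing between the bases $(y^b)$ and $(g_1^bg_2^{d-1-b})$ changes norms by a factor $\exp(O(dJH_v))$.
- By the lemmas of Gauss and Gelfond, the norm is multiplicative up to a factor $\exp(O(d\chi_v))$ for products of degree at most $d$.
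- $\|\tilde\phi\|\le n^{O(d\chi_v)}\|\phi\|$, by Newton interpolation at the zeros of $R_1$. These zeros have size at most $1$, and the divided differences of a power of $u$ are complete symmetric functions of them.

The expression
$$\sum_as_a(y)\frac{R(x_a,y)-R(x,y)}{x-x_a}$$
is a polynomial of degree less than $m$ in $x$ and less than $t+d$ in $y$. Make it vanish identically by imposing $m(t+d)$ linear conditions on $p$. For $i\in I$ with $y_i\notin U^+$, equation (9) and $R(x_i,y_i)=0$ then give
$$(Tp)_i=u(y_i)^{-t}\sum_a\frac{\tilde p_a(y_i)}{x_i-x_a}.$$
Since $mJ=o(t\eta)$, this has size at most $e^{\mu_i-t\eta H_v/2}\|p\|$.

Impose also the conditions of Step 3, and $(Tp)_i=0$ for those $i\in I\cap B$ with $y_i\in U^+$. By (6),
$$\sum_{a\in Z\cap B^\circ}f_U(a)\le\#\{i\in I\cap B:y_i\in U^+\}+J'td+m(t+d)+\frac{2\Delta_v}{t\eta H_v}.$$
Take expectations and multiply by $n/M$. Since $|B\setminus B^\circ|\le J'\eta n$, we obtain (8). Summed over all fine atoms, the errors in (8) are $O(J'^2n^{14/15})=O(nm^{-6})$.

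**Step 6: Case II, integrality.** Let $U=\{|y-z|\le\rho\}$ be the disc defining $A'$, and put $f=f_U$. Apply (8) to $U$ and to its complement, and use Lemma 8(b) for $\theta'$. This gives
$$\sum_B\Big||B\cap A'|-\frac1d\sum_{a\in B}f(a)\Big|\ll nm^{-6}.\tag{10}$$
It remains to show that $f$ is constant on each fine atom, after removing $O(nm^{-4})$ indices in all.

Put $\nu=2m^6$. Let $U_1$ be the disc with centre $z$ and radius $\rho e^{2H_v/\nu}$. Let $U_2$ be the complement of the concentric disc of radius $\rho e^{-2H_v/\nu}$. The number of roots of $R(x_a,\cdot)$ in the annulus $U_1\cap U_2$ is $f_{U_1}(a)+f_{U_2}(a)-d$. Sum (8) over $B$ for both sets, and use Lemma 8(b) again:
$$\frac1d\sum_{a=1}^n\big(f_{U_1}(a)+f_{U_2}(a)-d\big)\le\#\{i:y_i\in U_1^+\cap U_2^+\}+O(nm^{-6})\ll Jnm^{-6}.$$
So, for all but $O(nm^{-4})$ indices $a$, there is no root in the annulus.

Choose $\varrho_\pm$ with $|\varrho_\pm|=\rho e^{\pm H_v/\nu}$, and put
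$$\Phi_\pm(x)=\prod_{\zeta^\nu=1}R(x,z+\zeta\varrho_\pm).$$
Let $a$ be an index with no root in the annulus. Each finite root $y$ of $R(x_a,\cdot)$ contributes the factor
$$\frac{(y-z)^\nu-\varrho_+^\nu}{(y-z)^\nu-\varrho_-^\nu}$$
to $\Phi_+(x_a)/\Phi_-(x_a)$. Up to a factor $1+O(\chi_v/n)$, this has size $e^{2H_v}$ if $y\in U$, and size $1$ otherwise. Hence
$$\log|\Phi_+(x_a)/\Phi_-(x_a)|=2H_vf(a)+O(\chi_vd/n).$$

The polynomials $\Phi_\pm$ are nonzero and have degree at most $2m^7$. Apply Lemma 8(a), with parameter $m^{-11}$, to each of their zeros. Outside $O(nm^{-4})$ indices, the left side above varies by $O(m^{-4}H_v)$ on each fine atom. Since $f$ is integer-valued, it is constant there. Together with (10), this proves (II). ∎

## 7. Proof of Theorem 3

It remains to count the unclustered elements. Let $A_{v,1}(\theta),\dots,A_{v,J}(\theta)$ be the coarse sets of $\theta$ at $v\in S$. The *label* of an index at $v$ is the vector in $\{0,1\}^J$ that records which of these sets contain it.

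**Labels nearly determine distances.** Call a pair $(i,j)$ bad if $i$ is exceptional for $\xi=x_j$, or $j$ is exceptional for $\xi=x_i$, in Lemma 8(a) for the coarse system. There are $O(\varepsilon n^2)$ bad pairs.

In each coarse atom $B$ choose two independent uniform elements $a_B,b_B$. Let $i\in B$ and $j\in B'$. Then $\lambda_{ij}=\lambda_{a_Bb_{B'}}+O(\varepsilon H_v)$, unless one of the pairs $(i,j)$, $(a_B,j)$, $(a_B,b_{B'})$ is bad. The expected number of pairs $(i,j)$ for which this happens is $O(\varepsilon n^2)$.

So there is a table, indexed by pairs of occurring labels and with entries in $\varepsilon H_v\mathbb Z\cap[0,n^2H_v]$, that gives $\lambda_{ij}$ up to $O(\varepsilon H_v)$ for all but $O(\varepsilon n^2)$ pairs. Sort the unclustered elements by these tables and by the sizes $|A_{v,\alpha}|$, for all $v\in S$. This produces $\exp(O(sJ^2\log n))$ families. Fix one family $\mathcal Y$.

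**Lemma 11.** *Let $\theta,\theta'\in\mathcal Y$, and let $S_0$ be as in Proposition 10. Suppose that at each $v\in S_0$ their labels agree outside $O(\varepsilon n)$ indices. Then $\partial(\theta,\theta')\ll H/Q$.*

*Proof.* For $v\in S_0$ we have $|\lambda_{ij}-\lambda'_{ij}|\ll\varepsilon H_v$ outside a set $\mathcal P$ of $O(\varepsilon n^2)$ pairs.

Since $\sqrt\varepsilon\, n\ge q$, a sum of $O(\sqrt\varepsilon\, n)$ of the numbers $\lambda_{ij}$ with $i$ fixed is $O(\sqrt\varepsilon\, n\Lambda_{v,i})$. Apply this to each row of $\mathcal P$ with at most $\sqrt\varepsilon\, n$ entries. There are only $O(\sqrt\varepsilon\, n)$ other rows, and to their union we apply the same bound column by column. This gives $\sum_{\mathcal P}\lambda_{ij}\ll\sqrt\varepsilon\, n^2\Lambda_v(\theta)$, and likewise for $\theta'$.

For $v\in S\setminus S_0$ we use $\operatorname{avg}|\lambda_{ij}-\lambda'_{ij}|\le2H_v$. Therefore
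$$\partial(\theta,\theta')\le4\sum_{v\in S}w_v\operatorname{avg}_{i\ne j}|\lambda_{ij}-\lambda'_{ij}|\ll\varepsilon H+\sqrt\varepsilon\,QH+H/Q\ll H/Q.\qquad∎$$

**The polynomials.** Let $\theta\in\mathcal Y$, $v\in S$ and $1\le\alpha\le J$. To each atom $B$ of $\theta$ at $v$ we attach a list of integers. Coarse and fine atoms are treated as separate objects.

- If $B$ is coarse, list the integers within $nJ^{-3}$ of $|B||A_{v,\alpha}|/n$.
- If $B$ is fine, list the integers within $m^{-3}|B|$ of some $j|B|/d$, where $1\le d<m$ and $0\le j\le d$.

For fixed $v$, the total length of all these lists is
$$\ll J^2\cdot nJ^{-3}+Jm^2(nm^{-3}+J')\ll n/J .$$
Introduce variables $X_{v,\alpha,i}$ for $i\in[n]$, and define
$$P_\theta=\prod_{v,\alpha,B}\ \ \prod_{\substack{l\text{ in the list}\\ l\ne|B\cap A_{v,\alpha}(\theta)|}}\Big(\sum_{i\in B}X_{v,\alpha,i}-l\Big).$$
This polynomial has degree $O(n/J)$ in each of the $s$ blocks of $Jn$ variables. So all the $P_\theta$ lie in one real vector space of dimension $\exp(O(snJ^{-1}\log n))$.

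Let $P_\theta(\theta')$ be the value of $P_\theta$ at the indicator vectors of the sets $A_{v,\alpha}(\theta')$. By construction, $P_\theta(\theta)\ne0$.

Suppose that $\theta'\in\mathcal Y$ and $P_\theta(\theta')\ne0$. Whenever $|B\cap A_{v,\alpha}(\theta')|$ is in the corresponding list, it must equal $|B\cap A_{v,\alpha}(\theta)|$. The latter is $0$ or $|B|$, so the sets $A_{v,\alpha}(\theta)$ and $A_{v,\alpha}(\theta')$ then coincide on $B$. Now let $v\in S_0$ and apply Proposition 10.

- In case (I), the intersection number is in the list for every coarse atom. So all labels agree.
- In case (II), for each $\alpha$, the fine atoms whose intersection number is not in the list have total size $O(n/m)$. So the labels agree outside $O(Jn/m)=O(\varepsilon n)$ indices.

Lemma 11 gives $\partial(\theta,\theta')\ll H/Q$. By Lemma 6, this happens for at most one $\theta'\ne\theta$.

Thus, on any finite subset of $\mathcal Y$, the matrix $(P_\theta(\theta'))$ has nonzero diagonal and at most one other nonzero entry in each row. A directed graph with all out-degrees at most $1$ is $3$-colourable. So the matrix has a diagonal principal submatrix of at least one third of its size, and the corresponding polynomials are linearly independent. Hence
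$$|\mathcal Y|\le3\exp\big(O(snJ^{-1}\log n)\big).$$

Multiply by the number of families, add the bound of Proposition 9, and restore the factor $\exp(O(s\log n))$ from §3. The result is
$$|\mathcal X|\le\exp\big(O(snQ^{-1/3}\log n)\big).$$
Since $Q=\lfloor n^{1/(72000\kappa^2)}\rfloor$, Theorem 3 holds with any fixed $\gamma<1/(216000\kappa^2)$. ∎

## References

[BEG] A. Bérczes, J.-H. Evertse, K. Győry, *On the number of equivalence classes of binary forms of given degree and given discriminant*, Acta Arith. 113 (2004), 363–399. Numbering as in arXiv:math/0312234.

[Bh] M. Bhargava, *On the number of monogenizations of a quartic order*, with an appendix by S. Akhtari, arXiv:2111.04215.

[BM] B. J. Birch, J. R. Merriman, *Finiteness theorems for binary forms with given discriminant*, Proc. London Math. Soc. 24 (1972), 385–394.

[BoS] E. Bombieri, W. M. Schmidt, *On Thue's equation*, Invent. Math. 88 (1987), 69–81.

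[BP] E. Bombieri, J. Pila, *The number of integral points on arcs and ovals*, Duke Math. J. 59 (1989), 337–357.

[BS] F. Beukers, H. P. Schlickewei, *The equation $x+y=1$ in finitely generated groups*, Acta Arith. 78 (1996), 189–199.

[BZ] F. Beukers, D. Zagier, *Lower bounds of heights of points on hypersurfaces*, Acta Arith. 79 (1997), 103–111.

[D] R. M. Dudley, *Central limit theorems for empirical measures*, Ann. Probab. 6 (1978), 899–929.

[E1] J.-H. Evertse, *An explicit version of Faltings' Product Theorem and an improvement of Roth's lemma*, Acta Arith. 73 (1995), 215–248.

[E2] J.-H. Evertse, *A survey on monogenic orders*, Publ. Math. Debrecen 79 (2011), 411–422.

[E3] J.-H. Evertse, *Orders with few rational monogenizations*, arXiv:2301.01552.

[EG] J.-H. Evertse, K. Győry, *Discriminant Equations in Diophantine Number Theory*, Cambridge University Press, 2017.

[FW] P. Frankl, R. M. Wilson, *Intersection theorems with geometric consequences*, Combinatorica 1 (1981), 357–368.

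[PR] R. Pollack, M.-F. Roy, *On the number of cells defined by a set of polynomials*, C. R. Acad. Sci. Paris 316 (1993), 573–577.

[W] H. E. Warren, *Lower bounds for approximation by nonlinear manifolds*, Trans. Amer. Math. Soc. 133 (1968), 167–178.

[Y] X. Yuan, *Big line bundles over arithmetic varieties*, Invent. Math. 173 (2008), 603–649.
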